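\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\begin{document}

\title{Prime factors of polynomial values on arbitrary product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\in\Z[x,y]$ be irreducible of degree $d$, and not a polynomial in a single linear form. We show that for any sets $A,B\subseteq\{1,\dots,N\}$ of size at least $N^{1-c}$, a positive proportion of the values $F(a,b)$ have a prime factor larger than $N^{1+\delta}$. Here $\delta$ is any positive number below $1/(25(d-1))$, and $c=c(d,\delta)>0$. The exponent passes the limit of the large sieve by an amount independent of the densities of $A$ and $B$. The proof rests on the equidistribution of these values to factorable moduli as large as $N^{13/12-\epsilon}$.
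\end{abstract}
\maketitle

\section{Introduction}

Let $A,B\subseteq\{1,\dots,N\}$ be large sets about which nothing else is known, and let $F\in\Z[x,y]$. How large a prime factor must some value $F(a,b)$ with $a\in A$, $b\in B$ have? If $|A|,|B|\ge N^{1-o(1)}$, then the large sieve describes how often $F(a,b)$ is divisible by $p$ for most primes $p$ up to $N^{1-o(1)}$. This leads to
\begin{equation}\label{eq:barrier}
\max_{a\in A,\,b\in B}P^+(F(a,b))\ge N^{1-o(1)},
\end{equation}
where $P^+$ denotes the largest prime factor. The argument stops at $N$, since an arbitrary subset of $\{1,\dots,N\}$ is not equidistributed to larger moduli.

For $F=x+y$ the exponent $1$ is the truth, and S\'ark\"ozy and Stewart \cite{SS1} obtained sharp bounds for dense sets. For non-linear $F$ one expects much more. The best-studied case is $F=xy+1$, where S\'ark\"ozy and Stewart \cite{SS2} conjectured a lower bound of order $N^2$ for sets of positive density. Stewart \cite{Stewart}, Matom\"aki \cite{Matomaki} and Fouvry \cite{Fouvry} obtained exponents larger than $1$ for this polynomial, with a gain that disappears as the density tends to $0$.

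The same difficulty arises for general $F$. In Chebyshev's method one needs an upper bound for the number of pairs with $p\mid F(a,b)$ when $p>N$. Enlarging $A\times B$ to the whole box gives such a bound, but loses a factor $N^2/(|A||B|)$. For sets of density $o(1)$ this yields no fixed exponent above $1$, and we know of no earlier result giving one for general $F$.

In this paper we improve the exponent in \eqref{eq:barrier} for every irreducible polynomial that is truly in two variables, even for polynomially sparse sets. Call $F\in\Z[x,y]$ \emph{non-degenerate} if it is irreducible over $\Q$ and is not of the form $f(ux+vy)$ with $f\in\Q[t]$ and $u,v\in\Z$. Such a polynomial has total degree $d\ge2$.

\begin{thrm}[Large prime factors]\label{thrm:Large}
Let $F$ be non-degenerate of degree $d$, and let $0<\eta<1/25$. There is $c=c(d,\eta)>0$ such that if $N\ge N_0(F,\eta)$ and $A,B\subseteq\{1,\dots,N\}$ satisfy $|A|,|B|\ge N^{1-c}$, then
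\[
\#\Bigl\{(a,b)\in A\times B:\ P^+(F(a,b))>N^{1+\eta/(d-1)}\Bigr\}\ge\frac{1-25\eta}{2}\,|A||B|.
\]
\end{thrm}

For example, a positive proportion of the numbers $a^2+b^3$ have a prime factor above $N^{1.019}$. When $\eta$ is small, the theorem applies to nearly half of all pairs.

Our second result goes in the opposite direction. Divisors of size up to $N$ leave a cofactor of size about $N^{d-1}$, so $d-1$ is the corresponding limiting exponent for smooth values.

\begin{thrm}[Smooth values]\label{thrm:Smooth}
Let $F$ be non-degenerate of degree $d$, and let $\theta>d-13/12$. There are $c,c'>0$, depending only on $d$ and $\theta$, such that if $N\ge N_0(F,\theta)$ and $A,B\subseteq\{1,\dots,N\}$ satisfy $|A|,|B|\ge N^{1-c}$, then
\[
\#\{(a,b)\in A\times B:\ F(a,b)\ne0,\ P^+(F(a,b))\le N^\theta\}\ge c'|A||B|.
\]
\end{thrm}

Both theorems come from a mean value estimate for moduli beyond $N$. Put
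\begin{align*}
g(n)&:=\frac{1}{n^2}\#\{(x,y)\bmod n:\ F(x,y)\equiv0\Mod n\},\\
\Delta(n)&:=\frac{\#\{(a,b)\in A\times B:\ n\mid F(a,b)\}}{|A||B|}-g(n).
\end{align*}

\begin{thrm}[Distribution to large moduli]\label{thrm:Level}
Let $F$ be non-degenerate of degree $d$, let $0<\epsilon<1/(100d)$, and put $c=\epsilon^2/20$. Let $\cR$ be the set of square-free positive integers with no prime factor below $N^{\epsilon^2}$. If $A,B\subseteq\{1,\dots,N\}$ satisfy $|A|,|B|\ge N^{1-c}$, then
\[
\sum_{q\le N^{1-\epsilon}}\ \sum_{\substack{r\le N^{1/12-\epsilon}\\ qr\in\cR}}|\Delta(qr)|\ll_{F,\epsilon}N^{-3c}.
\]
\end{thrm}

Some restriction on small prime factors of the moduli is needed, because $A$ and $B$ may be badly distributed modulo small primes.

\begin{rmk}
Theorem \ref{thrm:Large} is false for $F=x+y$, while for $F=f(x)$ it would contain Chebyshev's problem in one variable. Our exponent is far from the expected value $d$. In particular, we obtain no equidistribution to prime moduli larger than $N$.
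\end{rmk}

\section{Outline}

To prove Theorem \ref{thrm:Level} we fix $q$ and group the pairs with $q\mid F(a,b)$ into grids
\[
\{(a+qi,\,b+qj):\ 1\le i,j\le L\},
\]
where $L$ is a small power of $N$. On each grid, two applications of Cauchy--Schwarz remove the sets $A$ and $B$. What remains is a count of rectangles whose corners satisfy congruences modulo $r_1,\dots,r_4\le R$. Since $F$ is non-degenerate, the points of the curve $F\equiv0\Mod q$ are equidistributed modulo $r_1r_2r_3r_4$. The total relative error is $O(R^6N^{-1/2})$, which accounts for the exponent $1/12$.

Holding a large factor of the modulus fixed while Cauchy--Schwarz removes the unknown coefficients is the mechanism behind the Type II estimates of Zhang \cite{Zhang}, Polymath \cite{Polymath} and Maynard \cite{Maynard}. For $F=xy+1$ our Proposition \ref{prpstn:TypeII} is essentially the balanced case of Zhang's estimate, and the exponent $1/12$ agrees with \cite[Proposition 5.3]{Maynard}. Those arguments use the congruence $mn\equiv a$ to solve for one variable, whereas grids allow an arbitrary curve.

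For Theorem \ref{thrm:Large} we use Erd\H{o}s's idea \cite{Erdos} of studying the $N$-smooth part $s$ of a polynomial value; see also Heath-Brown \cite{HB}. Roughly speaking, the mean of $\log s/\log N$ is at most $1$. If $F(a,b)$ has no prime factor above $N^{1+\eta/(d-1)}$, then $\log s/\log N$ lies near $0$, near $1$, or above $2-\eta$. The first case is rare. Theorem \ref{thrm:Level} lets us sieve $F(a,b)/s$ and show that the second is rare too. The third can then occur only about half of the time.

\section{Notation}

We fix a non-degenerate $F$ of degree $d$ and a number $0<\epsilon<1/(100d)$, and put
\[
z:=N^{\epsilon^2},\qquad c:=\epsilon^2/20,\qquad Q:=N^{1-\epsilon},\qquad R:=N^{1/12-\epsilon}.
\]
The set $\cR$ is as in Theorem \ref{thrm:Level}, and $A,B\subseteq\{1,\dots,N\}$ always have at least $N^{1-c}$ elements. We write $\PP$ for the uniform probability measure on $A\times B$, and $\E$ for an average. The letters $p,\ell$ denote primes, $e(t)=e^{2\pi it}$, and $P^+(0)=P^+(\pm1)=1$. The function $g$ is multiplicative, and $F_d$ is the homogeneous part of $F$ of degree $d$.

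Implied constants may depend on $F$ and $\epsilon$, and $N$ is large in terms of both. The notation $o(1)$ refers to $N\to\infty$. We write $\tilde o(1)$ for a quantity that tends to $0$ when first $N\to\infty$ and then $\epsilon\to0$, at a rate in $\epsilon$ depending only on $d$ and $\eta$. All estimates are uniform in $A$ and $B$.

We often use two simple facts. A non-zero integer of size $N^{O(1)}$ has $O(1)$ divisors in $\cR$. Also, by Mertens' theorem,
\begin{equation}\label{eq:Rsum}
\sum_{\substack{n\in\cR\\ n\le N^2}}\frac1n\le\prod_{z\le p\le N^2}\Bigl(1+\frac1p\Bigr)\ll1.
\end{equation}

\section{Main Propositions}

We deduce the theorems from three propositions, which are proved in Sections \ref{sec:TypeII}--\ref{sec:Small}. The first carries us past $N$.

\begin{prpstn}[Type II estimate]\label{prpstn:TypeII}
For any real sequences $\alpha_a,\beta_b$ bounded by $1$ and supported on $\{1,\dots,N\}$,
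\[
\sum_{q\le Q}\sum_{\substack{r\le R\\ qr\in\cR}}\Bigl|\sum_{\substack{a,b\\ q\mid F(a,b)}}\alpha_a\beta_b\bigl(\mathbf 1_{r\mid F(a,b)}-g(r)\bigr)\Bigr|\ll N^2z^{-1/4}.
\]
\end{prpstn}

The second is a routine consequence of the large sieve.

\begin{prpstn}[Moduli below $N$]\label{prpstn:Below}
We have
\[
\sum_{\substack{q\in\cR\\ q\le Q}}|\Delta(q)|\ll z^{-1/4}.
\]
\end{prpstn}

The third shows that the small primes, modulo which $A$ and $B$ may be badly distributed, usually make up little of $F(a,b)$. Call a pair $(a,b)$ \emph{typical} if $|F(a,b)|\ge N^{d-\epsilon}$ and
\[
|F(a,b)|=s_0s_1s_2,
\]
where $s_0\le N^\epsilon$ has only prime factors below $z$, $s_1$ is square-free with all prime factors in $[z,Q]$, and $s_2$ has only prime factors above $Q$.

\begin{prpstn}[Small prime factors]\label{prpstn:Small}
We have $\PP((a,b)\text{ is not typical})\le7d\epsilon$.
\end{prpstn}

\section{Preparatory lemmas}

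\begin{lmm}[Lines on the curve]\label{lmm:Lines}
There is a non-constant binary form $\Phi$ over $\Z$, with no zero in $\Z^2\setminus\{(0,0)\}$, such that the following holds for all large $p$. If $p\nmid\Phi(h,k)$, then $F$ has no factor $hx+ky-\gamma$ over $\overline{\F}_p$.

In particular, for large $p$, fixing either variable leaves at most $d$ solutions of $F(x,y)\equiv0\Mod p$ in the other, and $g(p)\le d/p$.
\end{lmm}

\begin{proof}
Suppose that $F$ has no linear factor over $\overline\Q$. Having a linear factor is a closed condition, defined over $\Z$, on ternary forms of degree $d$. Hence the homogenization of $F$ has no linear factor over $\overline\F_p$ for large $p$, and we may take $\Phi=h^2+k^2$.

Otherwise $F$ is a constant times a product of Galois conjugate linear polynomials. Take $\Phi(h,k)=F_d(k,-h)$. If this vanished at a non-zero integer point, then one factor, and so every factor, would have linear part proportional to $hx+ky$. This contradicts non-degeneracy. A factor $hx+ky-\gamma$ of $F$ modulo $p$ forces $p\mid F_d(k,-h)$, as required.

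For the last claim take $(h,k)=(1,0)$ and $(0,1)$.
\end{proof}

It follows that $g(n)\ll1/n$ for $n\in\cR$ with $n\le N^2$.

\begin{lmm}[Sums of local densities]\label{lmm:Mertens}
We have $\sum_{p\le X}g(p)\log p=\log X+O(1)$. Moreover, for $\epsilon\le\alpha<\beta\le2$ independent of $N$,
\[
\sum_{\substack{n\in\cR\\ N^\alpha\le n\le N^\beta}}g(n)=\bigl(e^{-\gamma_0}+\tilde o(1)\bigr)\frac{\beta-\alpha}{\epsilon^2},
\]
where $\gamma_0$ is Euler's constant.
\end{lmm}

\begin{proof}
Let $K$ be the field of definition of an absolutely irreducible factor of $F$. For large $p$, the number $\nu(p)$ of components of $F=0$ defined over $\F_p$ is the number of prime ideals of $K$ of norm $p$. Weil's theorem gives $g(p)=\nu(p)/p+O(p^{-3/2})$, so the first claim is Mertens' theorem for $K$.

Consequently, as $N\to\infty$, the terms of the second sum with $k$ prime factors tend to
\[
\frac1{k!}\int_{\substack{t_1,\dots,t_k\ge\epsilon^2\\ \alpha\le t_1+\dots+t_k\le\beta}}\frac{dt_1\cdots dt_k}{t_1\cdots t_k}.
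\]
The limit is therefore the same as with $1/n$ in place of $g(n)$. By Buchstab's theorem \cite[\S12.2]{Opera}, for fixed $u>1$ there are $(\omega(u)+o(1))z^u/\log z$ integers up to $z^u$ with no prime factor below $z$, and $\omega(u)\to e^{-\gamma_0}$ as $u\to\infty$. By partial summation the limit is $\epsilon^{-2}\int_\alpha^\beta\omega(t/\epsilon^2)\,dt$. Since $t/\epsilon^2\ge1/\epsilon$, the claim follows.
\end{proof}

\begin{lmm}[Upper bound sieve]\label{lmm:Sieve}
Let $s\in\cR$ with $s\le N^2$, and let $1\le D\le N$. The probability that $s\mid F(a,b)$ and that no prime $p\in[z,D]$ with $p\nmid s$ divides $F(a,b)$ is at most
\[
(1+o(1))\,g(s)\Bigl(\sum_{\substack{m\in\cR\\ m\le D}}g(m)\Bigr)^{-1}+O\Bigl(\sum_{\substack{m\le D^2\\ sm\in\cR}}|\Delta(sm)|\Bigr).
\]
\end{lmm}

\begin{proof}
Selberg's sieve \cite[Theorem 7.1]{Opera} gives the upper bound
\[
g(s)\Bigl(\sum_{\substack{m\le D\\ sm\in\cR}}\prod_{p\mid m}\frac{g(p)}{1-g(p)}\Bigr)^{-1}+\sum_{\substack{m\le D^2\\ sm\in\cR}}\tau_3(m)|\Delta(sm)|.
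\]
Here $\tau_3(m)\ll1$ and the product is at least $g(m)$. By \eqref{eq:Rsum}, the $m\in\cR$ with $m\le D$ and $(m,s)>1$ contribute $O(1/z)$ to $\sum g(m)$.
\end{proof}

\section{Proof of Theorem \ref{thrm:Level}}

For $qr\in\cR$ we have
\[
\Delta(qr)=\Bigl(\PP(qr\mid F(a,b))-g(r)\PP(q\mid F(a,b))\Bigr)+g(r)\Delta(q).
\]
Apply Proposition \ref{prpstn:TypeII}, with the indicator functions of $A$ and $B$, to the first term. Apply Proposition \ref{prpstn:Below} and \eqref{eq:Rsum} to the second. The total is $O(N^{2c}z^{-1/4})=O(N^{-3c})$. \qed

\section{Proof of Theorem \ref{thrm:Large}}

Put $\delta=\eta/(d-1)$, and let $\epsilon$ be small in terms of $d$ and $\eta$. We first show that most values have a prime factor in
\[
I:=[N^{(d+2)\epsilon},N^{\sqrt\epsilon}].
\]
Let $\lambda=\sum_{\ell\in I}g(\ell)$, so that $\lambda=-\log((d+2)\sqrt\epsilon)+o(1)$ by Lemma \ref{lmm:Mertens}. By Proposition \ref{prpstn:Below}, the number of $\ell\in I$ dividing $F(a,b)$ has mean $\lambda+o(1)$ and variance at most $\lambda+o(1)$. It therefore vanishes with probability at most $1/\lambda+o(1)=\tilde o(1)$.

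Let $\mathcal S$ be the set of typical pairs for which $F(a,b)$ has a prime factor in $I$ and none above $N^{1+\delta}$. By Proposition \ref{prpstn:Small},
\begin{equation}\label{eq:S}
\PP\bigl(P^+(F(a,b))\le N^{1+\delta}\bigr)\le\PP(\mathcal S)+\tilde o(1).
\end{equation}
For a pair in $\mathcal S$ write $s_1=N^\sigma$, and let $j$ be the number of prime factors of $s_2$, counted with multiplicity. These lie in $(N^{1-\epsilon},N^{1+\delta}]$, so
\[
d-2\epsilon-j(1+\delta)\le\sigma\le d-j(1-\epsilon)+o(1).
\]
Since $s_1$ has a prime factor in $I$, we have $\sigma\ge(d+2)\epsilon$, and hence $j\le d-1$. Let $\mathcal S_1$ consist of the pairs with $j=d-1$, and $\mathcal S_2$ of the rest of $\mathcal S$. Then
\[
1-\eta-2\epsilon\le\sigma\le1+d\epsilon\ \text{ on }\mathcal S_1,\qquad\sigma\ge2-\eta-2\epsilon\ \text{ on }\mathcal S_2.
\]
On the other hand, Proposition \ref{prpstn:Below} and Lemma \ref{lmm:Mertens} give
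\[
\E(\sigma\mathbf 1_{\mathcal S})\le\sum_{z\le p\le Q}\frac{\log p}{\log N}\,\PP(p\mid F(a,b))\le1+o(1).
\]
Therefore
\begin{equation}\label{eq:Budget}
(2-\eta)\PP(\mathcal S)\le1+\PP(\mathcal S_1)+\tilde o(1).
\end{equation}

To bound $\PP(\mathcal S_1)$ we sum over the possible values $s$ of $s_1$, applying Lemma \ref{lmm:Sieve} with $D=N^{1/24-\sqrt\epsilon}$. Each such $s$ has a prime factor $\ell\in I$. Each modulus in the remainder term then factors as $sm=qr$, with
\[
q=s/\ell\le N^{1-2\epsilon}\le Q,\qquad r=\ell m\le N^{1/12-\sqrt\epsilon}\le R.
\]
A given pair $(q,r)$ arises $O(1)$ times, so the remainders sum to $o(1)$ by Theorem \ref{thrm:Level}. Evaluating the main terms by Lemma \ref{lmm:Mertens}, we find
\[
\PP(\mathcal S_1)\le(1+\tilde o(1))\frac{\eta+(d+2)\epsilon}{1/24-\sqrt\epsilon-\epsilon}+o(1)=24\eta+\tilde o(1).
\]
With \eqref{eq:S} and \eqref{eq:Budget}, this gives
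\[
\PP\bigl(P^+(F(a,b))>N^{1+\delta}\bigr)\ge\frac{1-25\eta}{2-\eta}-\tilde o(1).
\]
For $\epsilon$ small and $N$ large, the right side exceeds $(1-25\eta)/2$. \qed

\section{Proof of Theorem \ref{thrm:Smooth}}

Take $\epsilon$ small enough that $d-13/12+7\epsilon\le\theta$. Let $Y(a,b)$ count the triples of primes with
\[
N^{1/2-2\epsilon}<p_1<p_2\le N^{1/2-\epsilon},\qquad N^{1/12-2\epsilon}<p_3\le R,\qquad p_1p_2p_3\mid F(a,b).
\]
Theorem \ref{thrm:Level}, with $q=p_1p_2$ and $r=p_3$, and Lemma \ref{lmm:Mertens} show that $\E Y$ tends to a positive constant depending only on $\epsilon$.

There are at most $N^{1/2+o(1)}$ pairs $1\le a,b\le N$ with $F(a,b)=0$. When $F$ is absolutely irreducible this is the theorem of Bombieri and Pila \cite{BP}, as $d\ge2$. Otherwise every rational zero lies on two distinct components, so there are $O(1)$ of them. Since $Y\le N^{13/12}$, these pairs contribute $o(1)$ to $\E Y$.

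For the other pairs, $Y$ is bounded in terms of $d$. Thus a positive proportion of pairs have $F(a,b)\neq0$ and $Y\ge1$. For these pairs $|F(a,b)|/(p_1p_2p_3)\ll N^{d-13/12+6\epsilon}$, and each $p_i$ is at most $N^{1/2}$. Hence $P^+(F(a,b))\le N^\theta$. \qed

\section{Further preparatory lemmas}

It remains to prove the three propositions. We need some more information about $F$.

\begin{lmm}[Exponential sums]\label{lmm:Weil}
For $q\in\cR$ with $q\le N$, and any integers $h,k$,
\[
E_q(h,k):=\sum_{\substack{x,y\bmod q\\ q\mid F(x,y)}}e\Bigl(\frac{hx+ky}q\Bigr)\ll q^{1/2}\,(q,\Phi(h,k))^{1/2}.
\]
\end{lmm}

\begin{proof}
Since $\Phi$ is homogeneous and $q$ has $O(1)$ prime factors, the Chinese remainder theorem reduces us to $q=p$. If $p\mid\Phi(h,k)$, use the trivial bound $dp$. Otherwise, by Lemma \ref{lmm:Lines}, $hx+ky$ is non-constant on every component of the curve. Bombieri's theorem \cite[Theorem 6]{Bombieri} bounds the sum over an absolutely irreducible plane curve of degree at most $d$ by $O_d(p^{1/2})$, provided that $p>d$ and the linear form is non-constant on it. Components not defined over $\F_p$, and intersections of components, contain $O(1)$ points over $\F_p$.
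\end{proof}

\begin{lmm}[Translates of the curve]\label{lmm:Shift}
Let $(u,v)\ne(0,0)$ be a pair of integers with $|u|,|v|\le N$. For all but $O(1)$ primes $p\ge z$, the system
\[
F(x,y)\equiv F(x+u,y+v)\equiv0\Mod p
\]
has $O(1)$ solutions.
\end{lmm}

\begin{proof}
Put $G(x,y)=F(x+u,y+v)$. If $G$ were a multiple of $F$, comparing top-degree terms would give $G=F$. Then $F$ would be invariant under all multiples of $(u,v)$, and so be a polynomial in $vx-uy$. Hence $F$ and $G$ are coprime, and $\operatorname{Res}_y(F,G)$ is a non-zero polynomial in $x$ of degree $O(1)$, with coefficients of size $N^{O(1)}$. It vanishes identically modulo only $O(1)$ primes $p\ge z$. For the other primes there are $O(1)$ choices of $x$, and then at most $d$ choices of $y$.
\end{proof}

\begin{lmm}[Small values and prime powers]\label{lmm:Powers}
The following estimates hold.
\begin{enumerate}
\item There are $O(N^{2-\epsilon/d})$ pairs $1\le a,b\le N$ with $|F(a,b)|<N^{d-\epsilon}$.
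\item For $p\le N$ there are $O(N^2/p^2+N)$ pairs $1\le a,b\le N$ with $p^2\mid F(a,b)$.
\item For $k\ge2$ we have $g(p^k)\ll\min(p^{-2},p^{-k/d})$.
\end{enumerate}
\end{lmm}

\begin{proof}
Choose $m\in\Z$ with $F_d(m,1)\ne0$. For fixed $x\in\Z$, factor
\[
F(x+my,y)=F_d(m,1)\prod_{i=1}^d(y-\rho_i)
\]
over $\mathbb C$ or $\overline\Q_p$. A value of size below $N^{d-\epsilon}$ requires $|y-\rho_i|\le N^{1-\epsilon/d}$ for some $i$, which gives (1). A value divisible by $p^k$ requires $|y-\rho_i|_p\ll p^{-k/d}$ for some $i$, which gives $g(p^k)\ll p^{-k/d}$.

For the other claims we may assume that $p$ is large. The polynomial $\operatorname{Res}_y(F,\partial F/\partial y)$ is non-zero, so it has $O(1)$ roots modulo $p$. If $x$ is not one of them, Hensel's lemma shows that $p^2\mid F(x,y)$ confines $y$ to at most $d$ classes modulo $p^2$. If $x$ is one of them, $y$ is confined to at most $d$ classes modulo $p$. This proves (2), and also $g(p^k)\le g(p^2)\ll p^{-2}$.
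\end{proof}

\section{Type II estimate}\label{sec:TypeII}

In this section we prove Proposition \ref{prpstn:TypeII}. Choose signs $\lambda_{q,r}$ to remove the absolute values, and set
\[
w_q(a,b):=\sum_{\substack{r\le R\\ qr\in\cR}}\lambda_{q,r}\bigl(\mathbf 1_{r\mid F(a,b)}-g(r)\bigr).
\]
Throughout the section $q$ runs over $\cR\cap[1,Q]$. The sum to be estimated is
\[
S:=\sum_q\sum_{\substack{a,b\\ q\mid F(a,b)}}\alpha_a\beta_bw_q(a,b).
\]
Let $L=\lfloor z\rfloor$, so that $qL\le N$. Fix a Schwartz function $\psi\ge0$, with $\psi\ge1$ on $[-1,1]$, whose Fourier transform $\widehat\psi$ is supported in $[-1,1]$. Given $q$ and $\mathbf i=(i,i',j,j')\in\{1,\dots,L\}^4$, let $(u_\nu,v_\nu)$ for $1\le\nu\le4$ be the points
\[
(qi,qj),\quad(qi',qj),\quad(qi,qj'),\quad(qi',qj').
\]

\begin{lmm}[Cauchy--Schwarz]\label{lmm:Cauchy}
We have $S^4\ll N^6S'$, where
\[
S':=\sum_q\E_{\mathbf i}\sum_{\substack{a,b\in\Z\\ q\mid F(a,b)}}\psi\Bigl(\frac aN\Bigr)\psi\Bigl(\frac bN\Bigr)\prod_{\nu=1}^4w_q(a+u_\nu,b+v_\nu).
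\]
\end{lmm}

\begin{proof}
Translation by $(qi,qj)$ preserves the condition $q\mid F(a,b)$. Hence
\[
S=\sum_q\sum_{\substack{|a|,|b|\le N\\ q\mid F(a,b)}}\E_{i,j}\,\alpha_{a+qi}\beta_{b+qj}w_q(a+qi,b+qj).
\]
Write $w(i,j)$ for the last factor. By Cauchy--Schwarz in $i$, and then in $(j,j')$, the fourth power of the inner average is at most
\[
\E_{j,j'}\bigl(\E_i\,w(i,j)w(i,j')\bigr)^2=\E_{\mathbf i}\prod_{\nu=1}^4w_q(a+u_\nu,b+v_\nu).
\]
This is non-negative for all $a,b$. There are $O(N^2\sum_qg(q))=O(N^2)$ triples $(q,a,b)$ in $S$. The lemma follows from H\"older's inequality on inserting the majorant $\psi$.
\end{proof}

Expanding the product gives a sum over $\mathbf r=(r_1,\dots,r_4)$, with $r_\nu\le R$ and $qr_\nu\in\cR$, of signs times the functions
\[
W(x,y)=W_{q,\mathbf i,\mathbf r}(x,y):=\prod_{\nu=1}^4\bigl(\mathbf 1_{r_\nu\mid F(x+u_\nu,y+v_\nu)}-g(r_\nu)\bigr).
\]
Each $W$ has period $M:=\operatorname{lcm}(r_1,\dots,r_4)\le R^4$, and $(M,q)=1$. Write $\langle W\rangle$ for its mean over $(\Z/M\Z)^2$.

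\begin{lmm}[Completion]\label{lmm:Completion}
We have
\[
\sum_{\substack{a,b\in\Z\\ q\mid F(a,b)}}\psi\Bigl(\frac aN\Bigr)\psi\Bigl(\frac bN\Bigr)W(a,b)=N^2\widehat\psi(0)^2g(q)\langle W\rangle+O\Bigl(\frac{N^{3/2}T(q)^{1/2}}q\Bigr),
\]
where, with $|\mathbf h|$ denoting the maximum norm on $\Z^2$,
\[
T(q):=\sum_{0<|\mathbf h|\le R^4}\frac{(q,\Phi(\mathbf h))}{|\mathbf h|}.
\]
Moreover, $\sum_qT(q)^{1/2}/q\ll R^2$.
\end{lmm}

\begin{proof}
First we note that
\begin{equation}\label{eq:L2}
\langle W^2\rangle\ll1/M.
\end{equation}
Indeed, $W^2\ll\prod_\nu(\mathbf 1_{r_\nu\mid F(x+u_\nu,y+v_\nu)}+1/r_\nu)$. Expand this product, and consider the term with indicator functions at the indices $\nu\in U$. By Lemma \ref{lmm:Lines} its mean is
\[
\ll\frac1{\operatorname{lcm}(r_\nu:\nu\in U)}\prod_{\nu\notin U}\frac1{r_\nu}\le\frac1M.
\]

Let $\widehat W(h,k)$ be the mean of $W(x,y)e((hx+ky)/M)$. By Poisson summation modulo $qM$ and the Chinese remainder theorem, the sum in the lemma equals
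\[
\frac{N^2}{q^2}\sum_{h,k\in\Z}\widehat\psi\Bigl(\frac{hN}{qM}\Bigr)\widehat\psi\Bigl(\frac{kN}{qM}\Bigr)E_q(h\overline M,k\overline M)\,\widehat W(h\overline q,k\overline q).
\]
Here $\overline M$ is the inverse of $M$ modulo $q$, and $\overline q$ that of $q$ modulo $M$. The zero frequency gives the main term. The other frequencies $\mathbf h=(h,k)$ satisfy $|\mathbf h|\le qM/N<M/2$, so they are distinct modulo $M$. By Cauchy--Schwarz, Parseval, \eqref{eq:L2} and Lemma \ref{lmm:Weil}, they contribute
\[
\ll\frac{N^2}{q^{3/2}}\Bigl(\frac1M\sum_{0<|\mathbf h|\le qM/N}(q,\Phi(\mathbf h))\Bigr)^{1/2}.
\]
In this sum $1/M\le q/(N|\mathbf h|)$, which gives the stated error term.

Finally, $\Phi(\mathbf h)$ is a non-zero integer of size $N^{O(1)}$, so it has $O(1)$ divisors in $\cR$. By \eqref{eq:Rsum} we obtain $\sum_q(q,\Phi(\mathbf h))/q\ll1$, and hence $\sum_qT(q)/q\ll R^4$. The last claim follows by Cauchy--Schwarz and \eqref{eq:Rsum}.
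\end{proof}

\begin{lmm}[Zero frequency]\label{lmm:Zero}
For all $q$ and $\mathbf i$ we have $\sum_{\mathbf r}|\langle W\rangle|\ll1$. If $i\ne i'$ and $j\ne j'$, this sum is $O(1/z)$.
\end{lmm}

\begin{proof}
If the $r_\nu$ are pairwise coprime, the four factors of $W$ are independent with mean zero, so $\langle W\rangle=0$. In general put $V_p=\{\nu:p\mid r_\nu\}$. Expanding $W$ gives
\[
|\langle W\rangle|\le\sum_{U\subseteq\{1,2,3,4\}}\ \prod_{p\mid M}\gamma_U(p,V_p),
\]
where $\gamma_U(p,V)$ is $g(p)^{|V\setminus U|}$ times the proportion of $(x,y)\bmod p$ with $p\mid F(x+u_\nu,y+v_\nu)$ for all $\nu\in V\cap U$. For non-empty $V$ we have $\gamma_U(p,V)\le d/p$. The sum over all $\mathbf r$ is therefore at most $16\prod_{z\le p\le R}(1+15d/p)\ll1$.

Now suppose that $i\ne i'$ and $j\ne j'$, so that the four points $(u_\nu,v_\nu)$ are distinct. Apply Lemma \ref{lmm:Shift} to their six differences. Outside a set of $O(1)$ primes, we find that $\gamma_U(p,V)\ll p^{-2}$ whenever $|V|\ge2$. Every $\mathbf r$ with $\langle W\rangle\ne0$ has $|V_p|\ge2$ for some $p\ge z$. Summing over this prime, and treating the other primes as before, gives the bound
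\[
\ll\sum_{p\ge z}\frac1{p^2}+\frac1z\ll\frac1z.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:TypeII}]
There are at most $R^4$ choices of $\mathbf r$, and the proportion of $\mathbf i$ with $i=i'$ or $j=j'$ is at most $2/L$. Lemmas \ref{lmm:Completion} and \ref{lmm:Zero} therefore give
\[
S'\ll N^2\Bigl(\frac1L+\frac1z\Bigr)\sum_qg(q)+N^{3/2}R^6\ll\frac{N^2}z+N^{2-6\epsilon}\ll\frac{N^2}z.
\]
By Lemma \ref{lmm:Cauchy}, $S\ll N^2z^{-1/4}$.
\end{proof}

\section{Moduli below $N$}

\begin{proof}[Proof of Proposition \ref{prpstn:Below}]
Put $\widehat A(\xi)=\E_{a\in A}e(a\xi)$. For a given $q$ set $f_A(x)=\PP(a\equiv x\Mod q)-1/q$ and
\[
\chi_A(q)^2:=q\sum_{x\bmod q}f_A(x)^2=\sum_{h=1}^{q-1}|\widehat A(h/q)|^2,
\]
with the same notation for $B$. Then
\[
\Delta(q)=\sum_{\substack{x,y\bmod q\\ q\mid F(x,y)}}\Bigl(\frac{f_A(x)+f_B(y)}q+f_A(x)f_B(y)\Bigr).
\]
By Lemma \ref{lmm:Lines}, each $x$ and each $y$ occurs $O(1)$ times in this sum. Cauchy--Schwarz gives
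\begin{equation}\label{eq:Delta}
\Delta(q)\ll\frac{\chi_A(q)+\chi_B(q)+\chi_A(q)\chi_B(q)}q.
\end{equation}
The large sieve inequality \cite[Theorem 7.11]{IK} states that
\[
\sum_{m\le X}\sum_{\substack{h\bmod m\\ (h,m)=1}}|\widehat A(h/m)|^2\le\frac{N+X^2}{|A|}.
\]
Each fraction in $\chi_A(q)^2$ has reduced denominator $m\in[z,Q]$. Summing over $q/m$ by \eqref{eq:Rsum}, and splitting $m$ into dyadic ranges, we obtain
\[
\sum_{\substack{q\in\cR\\ q\le Q}}\frac{\chi_A(q)^2}q\ll\frac{N/z+Q}{|A|}\ll\frac{N^c}z\le z^{-1/2}.
\]
The same holds for $B$. The proposition follows from \eqref{eq:Delta}, Cauchy--Schwarz and \eqref{eq:Rsum}.
\end{proof}

\section{Small prime factors}\label{sec:Small}

Finally we prove Proposition \ref{prpstn:Small}. The large sieve loses a factor $N^c$, which is too much for primes below $N^c$. We combine the basic inequality of Gallagher's larger sieve \cite{Gallagher} with a moment estimate instead. Put $z_0=(\log N)^{16}$.

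\begin{lmm}[Collisions modulo small primes]\label{lmm:Collide}
Let $\kappa_A(p)$ be the proportion of pairs $(a,a')\in A^2$ with $a\equiv a'\Mod p$. Then
\[
\sum_{z_0<p<z}\kappa_A(p)\log p\le3\log z.
\]
\end{lmm}

\begin{proof}
All primes in this proof lie in $(z_0,z)$. Let $\mu_p(x)$ be the proportion of $A$ lying in the class $x\bmod p$, so that
\[
\kappa_A(p)=\sum_{x\bmod p}\mu_p(x)^2=\E_{a\in A}\,\mu_p(a).
\]
For each $a\in A$, separating the term $a'=a$ gives
\begin{equation}\label{eq:Gallagher}
\sum_p\mu_p(a)\log p=\E_{a'\in A}\sum_{p\mid a-a'}\log p\le\log N+O(z/|A|)\le2\log N.
\end{equation}
In particular $\sum_p\kappa_A(p)\le2\log N$. Call a class $x\bmod p$ \emph{heavy} if $\mu_p(x)\ge p^{-1/8}$, and \emph{light} otherwise. We bound their contributions to $\E_{a\in A}\sum_p\mu_p(a)\log p$ separately.

The number $h_p$ of heavy classes modulo $p$ is at most $p^{1/4}\kappa_A(p)$. Let $H(a)$ be the product of the primes modulo which $a$ is heavy. If $H(a)>z$, then $H(a)$ has a divisor $m\in(z,z^2]$. Summing over square-free $m$, the number of such $a\le N$ is at most
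\[
\sum_{z<m\le z^2}\frac{2N}m\prod_{p\mid m}h_p\le\frac{2N}{z^{1/2}}\prod_p\Bigl(1+\frac{h_p}{p^{1/2}}\Bigr)\le\frac{2N}{z^{1/2}}\exp\Bigl(\frac{2\log N}{z_0^{1/4}}\Bigr)\ll\frac N{z^{1/2}}.
\]
We use \eqref{eq:Gallagher} for these $a$, and the bound $\log H(a)\le\log z$ for the others. The heavy classes thus contribute at most $\log z+O(N^cz^{-1/2}\log N)=\log z+o(1)$.

Let $f_p$ equal $\mu_p$ on the light classes and $0$ elsewhere. Its mean $m_p$ over all classes is at most $1/p$. For $z_0\le P<z$ put
\[
X_P(a):=\sum_{P<p\le2P}(f_p(a)-m_p),\qquad J:=\Bigl\lfloor\frac{\log N}{10\log2P}\Bigr\rfloor.
\]
Suppose first that $a$ is uniformly distributed modulo the product of these primes. The summands are then independent, have mean zero, and are bounded by $P^{-1/8}$. Their variances sum to at most
\[
\sum_{P<p\le 2P}\frac{\kappa_A(p)}{p}\le\frac{2\log N}{P}\le P^{-1/4}.
\]
Expand $X_P^{2J}$, and partition the $2J$ factors according to their prime. Partitions with a block of size one contribute nothing. A block of size $k\ge2$, summed over its prime, contributes at most $P^{-k/8}$. The mean of $X_P^{2J}$ is therefore at most $(2J)^{2J}P^{-J/4}$.

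The expansion has at most $N^{1/5}$ terms, each bounded by $1$ and of period at most $N^{1/5}$. Averaging over $1\le a\le N$ instead changes the mean by $O(N^{-3/5})$, which is $O(P^{-J/4})$. Since $J\ge\log N/(20\log2P)$, H\"older's inequality gives
\[
\E_{a\in A}|X_P(a)|\ll N^{c/(2J)}JP^{-1/8}\ll P^{10c-1/8}\log N\le P^{-1/10}\log N.
\]
Summing over $P=2^iz_0$, the light classes contribute at most
\[
\sum_p\frac{\log2p}p+O\Bigl(\log N\sum_P\frac{\log2P}{P^{1/10}}\Bigr)\le(1+o(1))\log z.
\]
Adding the two contributions proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prpstn:Small}]
Any set of $o(N^{2-2c})$ pairs has probability $o(1)$. By parts (1) and (2) of Lemma \ref{lmm:Powers}, we may therefore discard the pairs with $|F(a,b)|<N^{d-\epsilon}$, and those with $p^2\mid F(a,b)$ for some $p\in[z,Q]$. It remains to bound the part $s_0$ of $F(a,b)$ composed of primes below $z$. Write $s_0=s's''$, where $s'$ is the product of the primes in $(z_0,z)$ dividing $F(a,b)$ exactly once.

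By Lemma \ref{lmm:Lines} and the inequality $uv\le(u^2+v^2)/2$, for $p>z_0$ we have
\[
\PP(p\mid F(a,b))=\sum_{\substack{x,y\bmod p\\ p\mid F(x,y)}}\PP(a\equiv x)\,\PP(b\equiv y)\le\frac d2\bigl(\kappa_A(p)+\kappa_B(p)\bigr).
\]
Lemma \ref{lmm:Collide} and Markov's inequality now show that $s'>N^{\epsilon/2}$ with probability at most $6d\epsilon$.

Let $\mathcal M$ be the set of integers composed of primes below $z$ in which no prime above $z_0$ appears exactly once. Then $s''\in\mathcal M$, and we can build $s''$ within $\mathcal M$ by multiplying by one $p$ or $p^2$ at a time. If $s''>N^{\epsilon/2}$, it therefore has a divisor $m\in\mathcal M$ with $N^{\epsilon/2}<m\le N^{\epsilon/2}z^2\le N$. Put $\rho=1/(100d)$. By Rankin's trick and Lemma \ref{lmm:Powers}(3), the number of pairs $1\le a,b\le N$ for which this happens is
\begin{align*}
&\ll N^{2-\epsilon\rho/2}\sum_{m\in\mathcal M}g(m)m^\rho\\
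&\le N^{2-\epsilon\rho/2}\prod_{p\le z_0}\bigl(1+O(p^{-24/25})\bigr)\prod_{p>z_0}\bigl(1+O(p^{-49/25})\bigr)\le N^{2-\epsilon/(200d)+o(1)}.
\end{align*}
Here we used $g(p^k)\ll p^{-\min(k,2)}$ for $k\le4d$ and $g(p^k)\ll p^{-k/d}$ for $k>4d$, together with $z_0^{1/25}=o(\log N)$. Since $2c<\epsilon/(1000d)$, these pairs have probability $o(1)$.

All remaining pairs have $s_0\le N^\epsilon$, and so are typical. The discarded pairs have total probability at most $6d\epsilon+o(1)\le7d\epsilon$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bombieri} E. Bombieri, On exponential sums in finite fields, \emph{Amer. J. Math.} 88 (1966), 71--105.
\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.
\bibitem{Erdos} P. Erd\H{o}s, On the greatest prime factor of $\prod_{k=1}^xf(k)$, \emph{J. London Math. Soc.} 27 (1952), 379--384.
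\bibitem{Fouvry} \'E. Fouvry, On the greatest prime factor of $ab+1$, \emph{Indian J. Pure Appl. Math.} 45 (2014).
\bibitem{Opera} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem{Gallagher} P. X. Gallagher, A larger sieve, \emph{Acta Arith.} 18 (1971), 77--81.
\bibitem{HB} D. R. Heath-Brown, The largest prime factor of $X^3+2$, \emph{Proc. London Math. Soc.} 82 (2001), 554--596.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Matomaki} K. Matom\"aki, On the greatest prime factor of $ab+1$, \emph{Acta Math. Hungar.} 124 (2009).
\bibitem{Maynard} J. Maynard, Primes in arithmetic progressions to large moduli III: Uniform residue classes, arXiv preprint, 2020.
\bibitem{Polymath} D. H. J. Polymath, New equidistribution estimates of Zhang type, \emph{Algebra Number Theory} 8 (2014), 2067--2199.
\bibitem{SS1} A. S\'ark\"ozy and C. L. Stewart, On divisors of sums of integers II, \emph{J. Reine Angew. Math.} 365 (1986).
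\bibitem{SS2} A. S\'ark\"ozy and C. L. Stewart, On prime factors of integers of the form $ab+1$, \emph{Publ. Math. Debrecen} 56 (2000).
\bibitem{Stewart} C. L. Stewart, On the greatest prime factor of integers of the form $ab+1$, \emph{Period. Math. Hungar.} 43 (2001).
\bibitem{Zhang} Y. Zhang, Bounded gaps between primes, \emph{Ann. of Math.} 179 (2014), 1121--1174.
\end{thebibliography}
\end{document}
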